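# Static and dynamic points of view for diffusive random walks in i.i.d. environments: equivalence in dimension $d\ge3$ and singularity in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study uniformly elliptic random walks in i.i.d. environments with zero velocity, without symmetry or smallness assumptions. In the plane, we prove that the quenched invariance principle and the equivalence of the static and dynamic points of view exclude each other, unless the environment is balanced. In dimension $d\ge3$, we prove that the invariance principle holds uniformly in the starting point if and only if the two points of view are equivalent with a density having all positive and negative moments. In that case a local limit theorem with a prefactor also holds.

## 1. Introduction

### 1.1. Background

Let $d\ge2$ and $\mathcal E_d=\{\pm e_1,\dots,\pm e_d\}$. Let $\nu$ be a law on probability vectors $q=(q(e))_{e\in\mathcal E_d}$. We always assume uniform ellipticity: for some $\kappa>0$, all entries of all $q\in\operatorname{supp}\nu$ are at least $\kappa$. Put $\Omega=(\operatorname{supp}\nu)^{\mathbb Z^d}$ and $P=\nu^{\mathbb Z^d}$.

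In the environment $\omega\in\Omega$, the walk $(X_n)$ jumps from $y$ to $y+e$ with probability $\omega(y,e)$. Its *quenched* law from $x$ is $P^x_\omega$, and its *annealed* law is $\mathbb P^x=\int P^x_\omega\,dP$. Expectations under $P$ and $P^x_\omega$ are written $E$ and $E^x_\omega$.

The drift of $q$ is $b(q)=\sum_eq(e)e$. We call $P$ *balanced* if $b=0$ on $\operatorname{supp}\nu$.

### 1.2. Conditions for diffusivity

**Definition 1.1.** Condition (IP) holds if there is a deterministic positive definite matrix $\Sigma$ such that, for $P$-a.e. $\omega$, the law of $X_{\lfloor n\cdot\rfloor}/\sqrt n$ under $P^0_\omega$ converges to that of centered Brownian motion with covariance $\Sigma$.

Condition (UIP) holds if, for $P$-a.e. $\omega$, the same is true of $(X_{\lfloor n\cdot\rfloor}-x_n)/\sqrt n$ under $P^{x_n}_\omega$, for every sequence $x_n=O(\sqrt n)$.

The next condition involves only two moments of an exit position. It contains no rate and no information about time.

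**Definition 1.2.** Condition (H) holds if there is a positive definite matrix $A$ such that every polynomial $g$ of degree at most two with $\operatorname{tr}(A\nabla^2g)=0$ satisfies
$$\max_{|x|\le r/5}\big|E^x_\omega\, g(X_\tau/r)-g(x/r)\big|\to0\quad\text{in $P$-probability as }r\to\infty .$$
Here $\tau$ is the exit time from $\{|x|\le r\}$.

### 1.3. The environment viewed from the particle

Let $\sigma_x\omega=\omega(x+\cdot)$. The process $\sigma_{X_n}\omega$ is a Markov chain on $\Omega$. The static and dynamic points of view are called *equivalent* if this chain has an invariant probability measure $Q\ll P$. We then say that *$Q$ exists*, and write $f=dQ/dP$.

By Kozlov's theorem [Ko], such a $Q$ is unique and ergodic, and $f>0$ a.s. In particular, $X_n/n\to v:=E_Q[b(\omega(0))]$ a.s.

**Definition 1.3.** Condition (E) holds if $Q$ exists, $v=0$, and $E[f^p]<\infty$ for every $p\in\mathbb R$.

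### 1.4. Main goal

Berger, Cohen and Rosenthal [BCR] worked in $d\ge4$ under Sznitman's ballisticity condition (T). They proved that $Q$ exists, that $f$ has all positive moments, and that
$$\sum_x\big|P^0_\omega(X_n=x)-\mathbb P^0(X_n=x)f(\sigma_x\omega)\big|\to0\qquad P\text{-a.s.}\tag{1.1}$$
They expected these results to hold for $d=3$, and $Q$ not to exist for $d=2$. Our goal is to answer the same questions for diffusive walks with zero velocity, where regeneration times are not available.

### 1.5. Known results

For ballistic walks, $Q$ was constructed by Alili [Al] in $d=1$ and by Bolthausen and Sznitman [BS] at low disorder in $d\ge4$. Peretz [Pe] extended the existence of $Q$ and (1.1) to all $d\ge2$ under (T). Thus the planar prediction of [BCR] is false for the walks considered there. Recent preprints [OA] prove the directional zero–one law and that directional transience implies ballisticity. We do not use them.

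Less is known at zero velocity. Lawler [La] proved that balanced environments admit $Q$ and satisfy (IP). For small isotropic perturbations of simple random walk in $d\ge3$, Bricmont and Kupiainen [BK] proved the invariance principle. Exit laws of small perturbations were analyzed in [BZ, BB], and an anisotropic invariance principle was obtained in [Ba]. Fehrman [Fe] constructed an invariant measure for the perturbative isotropic diffusions of Sznitman and Zeitouni [SZ].

For Dirichlet environments, which are not uniformly elliptic, Sabot [Sa] determined when $Q$ exists in $d\ge3$. Perrel and Sabot [PS] showed that recurrence excludes $Q$ in $d=2$. Both arguments rest on exact identities of the Dirichlet model.

### 1.6. Main results

Our first theorem shows that the planar prediction of [BCR] is correct for diffusive walks, with balanced environments as the only exception.

**Theorem 1.4.** *Let $d=2$ and assume (IP). Then $Q$ exists if and only if $P$ is balanced. If $P$ is not balanced, then*
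$$\frac1n\sum_{k<n}E\Big[d_{\rm TV}\big(P^0_\omega(X_k\in\cdot),\,\mathbb P^0(X_k\in\cdot)\big)\Big]\to1,\tag{1.2}$$
*and (1.1) fails for every measurable $f\ge0$.*

In higher dimensions the situation is the opposite.

**Theorem 1.5.** *Let $d\ge3$. Then (H), (E) and (UIP) are equivalent, and they imply transience.*

Write $x\leftrightarrow n$ if $n+\sum_ix_i$ is even. Let $\mathfrak g_n$ be the centered Gaussian density with covariance $n\Sigma$.

**Theorem 1.6.** *Let $d\ge3$ and assume one of the conditions of Theorem 1.5. Then*
$$\delta_n:=\sum_{x\leftrightarrow n}\big|P^0_\omega(X_n=x)-2\mathfrak g_n(x)f(\sigma_x\omega)\big|$$
*tends to zero a.s., and $E\delta_n\le Cn^{-c}$ for some $c>0$. Moreover, (1.1) holds.*

**Corollary 1.7.** *Let $d\ge3$. Suppose $\nu$ is invariant under the reflections in the coordinate hyperplanes, and is supported in a sufficiently small neighborhood of the uniform vector. Then (E), (UIP) and the conclusions of Theorem 1.6 hold.*

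This includes the environments of [BK]. To deduce the corollary, we use [BB, Theorem 1.2]. It gives a symmetric vector $p_\infty$ close to the uniform one, with the following property. For every $\eta>0$, after smoothing at a distance depending only on $\eta$, the exit laws from $\{|x|\le r\}$ of our walk and of the $p_\infty$-walk are $\eta$-close in total variation. This holds for all starting points $|x|\le r/5$ simultaneously, with probability tending to one. Hence (H) holds with $A=\operatorname{diag}(p_\infty(e_i))$.

### 1.7. Remarks about the hypotheses

We do not prove that all walks with zero velocity are diffusive. In the plane, diffusive behavior is predicted at least for weak isotropic disorder [Fi], but we do not verify (IP) for any non-balanced law. Theorem 1.4 says that, for every such law, (IP) and the existence of $Q$ cannot both hold.

We expect that a planar $Q$ exists only in the ballistic and balanced cases. Proposition 5.1, which does not assume (IP), shows that any further example must be superdiffusive or have $E[1/f]=\infty$. In $d\ge3$, we do not know whether (IP) implies (UIP).

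### 1.8. Structure of the paper and general remarks

Section 2 collects the tools. Section 3 bounds the probability of crossing an annulus from the worst starting point. In Section 4 we use this to show that, under (IP), a planar density $f$ would have all negative moments. Section 5 derives a contradiction from this. Section 6 proves that (H) implies (E), Section 7 completes Theorem 1.5, and Section 8 proves the local limit theorem.

Several ideas come from elsewhere.

- Section 3 goes around bad clusters as in [AP].
- Section 4 ends with a restarting argument like that of Khasminskii's lemma.
- Section 5 is an Imry–Ma argument in the spirit of Aizenman and Wehr [AW], combined with stochastic two-scale convergence [BMW].
- Sections 6 and 7 pair an Efron–Stein inequality with energy estimates, as Gloria and Otto [GO] did for random conductances.
- Section 8 uses the entropy method of [BDKY].

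Constants $c,C$ may vary between occurrences, while numbered constants are fixed. All of them are deterministic.

## 2. Notation and other preliminary results

### 2.1. Notation

Let $B(x,r)$ be the Euclidean ball, $B_r=B(0,r)$, and $\mathcal F_r=\sigma(\omega(x):x\in B_r)$. The hitting time of $\Lambda$ is $T_\Lambda$. We write $p_n(x,y)$ for the quenched transition probabilities and $G$ for the Green function. The Green function of the walk killed on leaving $\Lambda$ is $G_\Lambda$. Put
$$Ku(x)=\sum_e\omega(x,e)u(x+e),\qquad\nabla_eu(x)=u(x+e)-u(x),\qquad|\nabla u|^2=\sum_e(\nabla_eu)^2.$$
Harmonic means $Ku=u$. The operator $K$ acts on measures from the right.

For $t\ge2$ put $\lambda=1/t$. Let $N$ be an independent variable that equals $k\ge0$ with probability $\lambda(1-\lambda)^k$. Define
$$G_t=\sum_{k\ge0}(1-\lambda)^kK^k,\qquad\pi_t(y)=\lambda\sum_xG_t(x,y).$$
Then $\lambda G_tg(x)=E^x_\omega g(X_N)$, and
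$$\pi_t=\lambda+(1-\lambda)\pi_tK,\qquad E\pi_t(0)=1,\qquad\lambda\le\pi_t\le Ct^d.\tag{2.1}$$

If $Q$ exists, put $\pi(x)=f(\sigma_x\omega)$. Invariance of $Q$ is equivalent to $\pi K=\pi$. The reversed walk has transition probabilities $\pi(y+e)\omega(y+e,-e)/\pi(y)\ge\kappa^2$, and we denote its operator by $\check K$. Its environment chain is stationary and ergodic under $Q$. Since $\pi_t/\pi=\lambda\sum_k(1-\lambda)^k\check K^k(1/\pi)$, the mean ergodic theorem gives
$$\pi_t(0)\to f\quad\text{in }L^1(P).\tag{2.2}$$

An event depending on $t$ holds *with overwhelming probability* (w.o.p.) if its failure probability decays faster than every power of $t$. We write $a_t\lessapprox b_t$ if $a_t\le C_{\varepsilon,M}(t^\varepsilon b_t+t^{-M})$ for all $\varepsilon,M>0$. The same notation is used with other large parameters.

Suppose $\|Z_t\|_p\lessapprox1$ for every $p$, and each moment of $Y_t$ is bounded by a power of $t$. Splitting according to whether $|Z_t|\le t^\varepsilon$ gives
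$$\|Z_tY_t\|_p\lessapprox\|Y_t\|_p .\tag{2.3}$$
The same holds with $Z_t$ replaced by the maximum of polynomially many of its shifts.

### 2.2. Changing the environment at one site

Let $\omega^{z,q}$ be $\omega$ with $\omega(z)$ replaced by $q\in\operatorname{supp}\nu$. A superscript $z$ marks quantities computed in $\omega^{z,q}$.

**Lemma 2.1.** *Let $g$ be a deterministic function of polynomial growth, and let $u=\lambda G_tg$. Then:*

1. *$G^z_t(x,z)\le\kappa^{-1}G_t(x,z)$.*
2. *$u^z(x)-u(x)=(1-\lambda)G^z_t(x,z)\sum_e(q(e)-\omega(z,e))\nabla_eu(z)$.*
3. *$\sum_zG_t(x,z)|\nabla u|^2(z)\le CE^x_\omega[g(X_N)^2]$.*

*Proof.* The function $h(x)=E^x_\omega[(1-\lambda)^{T_z}]$ does not depend on $\omega(z)$, and
$$G_t(x,z)=h(x)\Big/\sum_e\omega(z,e)\big(1-(1-\lambda)h(z+e)\big).$$
This gives (1). Part (2) is the resolvent identity. For (3), the equation $u=\lambda g+(1-\lambda)Ku$ implies
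$$u^2-(1-\lambda)K(u^2)+\lambda(g-u)^2+(1-\lambda)\sum_e\omega(\cdot,e)(\nabla_eu)^2=\lambda g^2 .$$
Apply $G_t$ and use ellipticity. ∎

### 2.3. A moment inequality

The following form of the Efron–Stein inequality is [BBLM, Theorem 2], applied conditionally. For bounded measurable $F$, $p\ge2$ and $\Lambda\subset\mathbb Z^d$,
$$\big\|F-E[F\mid\omega|_\Lambda]\big\|_{L^p(P)}\le C_p\Big\|\Big(\sum_{z\notin\Lambda}\sup_q\big(F(\omega^{z,q})-F(\omega)\big)^2\Big)^{1/2}\Big\|_{L^p(P)}.\tag{2.4}$$

## 3. Crossing an annulus

This section turns a qualitative ability to steer the walk into moment bounds. It applies to all $d\ge2$.

Fix a norm $|x|_A=(x\cdot A^{-1}x)^{1/2}$, with $A$ scaled so that $|e|_A\le1/2$ for $e\in\mathcal E_d$. Define the shells
$$S_0=\{0\},\qquad S_k=\{x\in\mathbb Z^d:2^k<|x|_A\le2^k+\tfrac12\}\quad(k\ge1).$$
The walk cannot jump over a shell. For $k\ge1$ let
$$q_k^\pm=\min_{y\in S_k}P^y_\omega(T_{S_{k\pm1}}<T_{S_{k\mp1}}).$$
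These variables depend only on the sites strictly between $S_{k-1}$ and $S_{k+1}$. They are therefore independent along even $k$, and also along odd $k$.

Partition $\mathbb Z^d$ into blocks $\Delta_j=(sj+[0,s)^d)\cap\mathbb Z^d$. Given constants $c_0,C_0$, call $\Delta_j$ *good* if, for all $x\in\Delta_j$ and $e\in\mathcal E_d$,
$$P^x_\omega\big(\text{the walk hits }\Delta_{j+e}\text{ before leaving }B(sj,C_0s)\big)\ge c_0 .$$
We call such a move a *steered step*. Let $\theta(s)$ be the probability that a block is bad, that is, not good.

**Proposition 3.1.** *Suppose $\theta(2^i)\to0$ for some $c_0>0$ and $C_0<\infty$. Then there is $c_1\in(0,1)$ such that, for all $p\ge1$ and $k\ge1$,*
$$E\big[(q^\pm_k)^{-p};\,q_k^\pm<c_1\big]\le C_p\Big(2^{-k}+\sum_{i=0}^k2^{i-k}\theta(2^i)\Big).$$

The idea is that the walk always leaves a bad cluster, after which it can be steered around it. This controls all but the extreme tail, which is handled by averaging over routes.

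*Proof.* Put $r=2^k$, which we may assume large. For $y\in S_k$, let $I$ be the segment from $y$ to $3y$ in the case of $q^+_k$, and from $y$ to $y/4$ in the case of $q^-_k$. Call a path from $y$ *successful* if it stays within $|\cdot|_A$-distance $r/10$ of $I$ and comes within $r/10$ of the other end. A successful path realizes the event in the definition of $q^\pm_k$.

For dyadic $s=r/M$, choose a self-avoiding nearest-neighbor path $\gamma$ of blocks that joins the ends of $I$ and stays within $Cs$ of $I$. We can take it to have at most $LM$ blocks, where $L=L(d,A)$.

*Step 1. There are $C_1,M_0$ such that, for dyadic $M\in[M_0,r]$,*
$$P(q^\pm_k<e^{-C_1M})\le\big(C\theta(r/M)^c\big)^M.\tag{3.1}$$
Blocks are $*$-adjacent if their indices are at $\ell^\infty$-distance one. Fix a small $\delta>0$. There are at most $C^M$ $*$-connected sets of at most $(L+1)M$ blocks that meet $\{|x|_A\le4r\}$. Goodness has a bounded range of dependence in the block index. Hence, outside an event of the probability in (3.1), each of these sets contains fewer than $\delta M$ bad blocks. In that case, for every $y$, the bad $*$-clusters meeting $\gamma$ have fewer than $\delta M$ blocks in total.

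For such a cluster $\mathcal C$, let $\hat{\mathcal C}$ consist of $\mathcal C$ and the blocks that have no nearest-neighbor path to infinity avoiding $\mathcal C$. Let $\partial\mathcal C$ be the set of blocks outside $\hat{\mathcal C}$ that are $*$-adjacent to $\mathcal C$. All blocks of $\partial\mathcal C$ are good. By Kesten's boundary theorem [Ke, Ti], $\partial\mathcal C$ is nearest-neighbor connected.

Steer the walk along $\gamma$. Whenever it reaches, or starts in, a block of $\gamma$ belonging to a bad cluster $\mathcal C$, let it run freely until it leaves $\hat{\mathcal C}$. This happens a.s., and the walk is then in $\partial\mathcal C$. If $\hat{\mathcal C}$ contains the end of $\gamma$, stop. Otherwise steer along $\partial\mathcal C$ to the block that follows the last block of $\gamma$ in $\hat{\mathcal C}$, and continue.

Each cluster is used at most once, so there are at most $(L+3^d\delta)M$ steered steps. The walk stays within $C(\delta M+1)s$ of $I$. It is therefore successful if $\delta$ is small and $M_0$ is large. The strong Markov property gives (3.1).

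*Step 2. For every $\varepsilon>0$,*
$$P(q_k^\pm<e^{-\varepsilon r})\le C_\varepsilon e^{-c_\varepsilon r^d}.\tag{3.2}$$
Fix a small $\eta>0$, and then a dyadic $s\ge1/\eta$ with $\theta(s)\le\eta^{d+1}$. Split the blocks into boundedly many independent families and apply Hoeffding's inequality. Outside an event of probability $C_\eta e^{-c_\eta r^d}$, at most $C\eta^{d+1}M^d$ of the blocks meeting $\{|x|_A\le4r\}$ are bad.

Consider the translates $\gamma+j$ with $|j|_\infty\le\eta M$. Each block lies in at most $LM$ of them, so some translate has at most $C\eta M$ bad blocks. Use ellipticity to force the walk to its first block. Then follow the translate, steering out of good blocks and forcing the walk out of bad ones. This produces a successful path with probability at least $\kappa^{C\eta r}c_0^{LM}\ge e^{-C\eta r}$, where $C$ does not depend on $\eta$. This proves (3.2).

*Step 3.* Enlarge $M_0$ so that $cM_0\ge2$ in (3.1), and put $c_1=e^{-C_1M_0}$. Given $p$, there is a dyadic $s_0$ such that the right side of (3.1) is at most $\theta(r/M)e^{-(2pC_1+1)M}$ whenever $M_0\le M\le r/s_0$. For these $M$,
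$$E\big[(q_k^\pm)^{-p};\,e^{-2C_1M}\le q_k^\pm<e^{-C_1M}\big]\le M^{-1}\theta(r/M).$$
Sum over dyadic $M$. On the remaining event $q^\pm_k<e^{-C_1r/s_0}$, use (3.2) and the deterministic bound $q^\pm_k\ge\kappa^{Cr}$. Since $d\ge2$, its contribution is at most $C_p/r$. ∎

## 4. Negative moments of the Radon–Nikodym derivative in the plane

The goal of this section is the following statement.

**Proposition 4.1.** *Let $d=2$. If (IP) holds and $Q$ exists, then $E[f^{-p}]<\infty$ for every $p>0$.*

We assume these hypotheses throughout the section, and take $|x|_A=|x|/2$. We bound $f$ from below by the stationary flux across an annulus. Fluxes at two scales are related by a factor that depends only on the environment between the scales. A very small $f$ then requires many independent unlikely events.

### 4.1. Consequences of planarity

In the plane, the walk from the origin gives information about all starting points.

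**Lemma 4.2.** *Let $U\subset\mathbb R^2$ be an open disc or annulus, let $W\subset U$ be compact, and let $\eta>0$. There is $c>0$ such that the following holds a.s. for all large integers $r$. For every site $x\in rW$ and every lattice path $\Gamma$ of diameter at least $\eta r$ that meets $rW$,*
$$h(x):=P^x_\omega(\text{the walk hits }\Gamma\text{ before leaving }rU)\ge c .$$

*Proof.* Cover $W$ by finitely many closed squares $O_i$ whose concentric enlargements $5O_i$ lie in $U$ and have diameter less than $\eta$. Choose a polygonal curve on $[0,3]$ starting at the origin, with the following property. During each of $[1,2]$ and $[2,3]$, it stays in $U$ and traverses the four sides of every $3O_i$, each slightly prolonged at both ends.

A path sufficiently close to this curve stays in $U$ during $[1,3]$. In each of the two time intervals, its trace separates every $O_i$ from the complement of $5O_i$. By (IP) and the full support of Brownian motion, $X_{r^2\cdot}/r$ is that close with $P^0_\omega$-probability at least $c$, for all large $r$.

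The function $h$ is superharmonic in $rU$. By the minimum principle, there is a lattice path $\Gamma'$ from $x$ to the complement of $rU$ on which $h\le h(x)$. On the event just described, the walk from the origin meets $\Gamma'$ during $[r^2,2r^2]$. It then meets $\Gamma$ during $[2r^2,3r^2]$, without leaving $rU$ in between. The strong Markov property at the first visit to $\Gamma'$ after time $r^2$ gives $c\le h(x)$. ∎

We record two consequences. First, take $j=(20,0)$, $U=B(j,5)$, $W=\overline{B(j,3)}$ and $r=s=2^i$, and let $\Gamma$ be a row of $\Delta_{j+e}$. With $C_0=5$ and a suitable $c_0$, the block $\Delta_j$ is a.s. good for all large $i$. The discs $2^iU$ are disjoint, so the second Borel–Cantelli lemma gives $\sum_i\theta(2^i)<\infty$.

The bounds in Proposition 3.1 are therefore summable in $k$. By independence along even and along odd $k$,
$$\Pi:=\prod_{k\ge1}\max(1,c_1/q^-_k)\quad\text{has all moments.}\tag{4.1}$$

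Second, a.s. for all large $k$, every $h\ge0$ that is harmonic strictly between $S_{k-1}$ and $S_{k+1}$ satisfies
$$\max_{S_k}h\le C_2\min_{S_k}h.\tag{4.2}$$
To see this, take $U=\{0.6<|x|_A<1.9\}$. The maximum principle gives a path $\Gamma$ from $S_k$ to the complement of $2^kU$ on which $h\ge\max_{S_k}h$. Apply Lemma 4.2 and optional stopping.

### 4.2. The flux across an annulus

Let $D_k=\{x\in\mathbb Z^2:|x|_A\le2^{k+1}\}$. Leaving $D_k$ is the same as hitting $S_{k+1}$. For $x\in S_k$, define
$$m_k(x)=\sum_{z\notin D_k}\ \sum_{y\in D_k}\pi(z)p_1(z,y)P^y_\omega\big(T_{S_k}<T_{S_{k+1}},\,X_{T_{S_k}}=x\big),\qquad J_k=\sum_{x\in S_k}m_k(x).$$
Solving $\pi K=\pi$ in the finite set $D_k$ and using the strong Markov property gives
$$\pi(y)=\sum_{x\in S_k}m_k(x)G_{D_k}(x,y)\qquad\text{for }|y|_A\le2^k+\tfrac12 .\tag{4.3}$$
In particular, $f\ge c(k)J_k$ by ellipticity.

**Lemma 4.3.** *Almost surely, $c\le J_k\le C$ for all large $k$.*

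*Proof.* Let $h(x)=\sum_{y\in D_{k-2}}G_{D_k}(x,y)$. By (IP), with probability at least $c$ the walk from the origin reaches $S_k$ and afterwards spends $4^k$ steps in $D_{k-2}$ before leaving $D_k$. Thus $\max_{S_k}h\ge c4^k$, and (4.2) gives $\min_{S_k}h\ge c4^k$. By (4.3) and the spatial ergodic theorem, $c4^kJ_k\le\pi(D_{k-2})\le C4^k$.

For the lower bound, count only the last $4^k$ steps before the exit in (4.3). This gives
$$\sum_{y\in D_{k-2}}\pi(y)P^y_\omega(\text{the walk leaves }D_k\text{ within }4^k\text{ steps})\le4^kJ_k .$$
By (IP), for suitable $c$ and $k_0$ the event
$$\mathcal G=\big\{P^0_\omega(|X_{4^k}|_A>2^{k+2})\ge c\text{ for all }k\ge k_0\big\}$$
has positive probability. The ergodic theorem for $f1_{\mathcal G}$ shows that the sum above is at least $c4^k$ for large $k$. ∎

*Proof of Proposition 4.1.* For $1\le j<k$, put $h(x)=P^x_\omega(T_{S_j}<T_{S_{k+1}})$ and
$$Y(j,k)=\frac{\min_{S_k}h}{\max_{S_{j+1}}(1-h)} .$$
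This depends only on the sites strictly between $S_j$ and $S_{k+1}$. Also $Y(k-1,k)\ge q_k^-$.

Insert (4.3) into the definition of $J_j$. We get $J_j=\sum_xm_k(x)E^x_\omega\mathcal N$, where $\mathcal N$ is the number of passages from $S_{j+1}$ to $S_j$ before the walk leaves $D_k$. After each passage the walk returns to $S_{j+1}$, and it makes no further passage with probability $1-h$. Hence
$$\frac{h(x)}{\max_{S_{j+1}}(1-h)}\le E^x_\omega\mathcal N\le\frac{h(x)}{\min_{S_{j+1}}(1-h)} .$$
It follows that
$$J_j\ge Y(j,k)J_k\quad\text{for all }j<k.\tag{4.4}$$
By (4.2), it also follows that $J_j\le C_2^2Y(j,k)J_k$ when $j$ is large. By Lemma 4.3, there is thus $c_2\in(0,1)$ such that a.s. $Y(j,k)\ge c_2$ for all $k>j\ge j_0(\omega)$.

Fix $\delta>0$. Choose a deterministic $j_1$ such that $P(\exists k>j:Y(j,k)<c_2)\le\delta$ for every $j\ge j_1$. Define
$$k_m=\inf\{k>j_m:Y(j_m,k)<c_2\},\qquad j_{m+1}=k_m+1,$$
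and let $L$ be the number of finite $k_m$. The event $\{k_m=k\}$ depends only on the sites in $D_k$, while $Y(k+1,\cdot)$ depends only on sites outside $D_k$. Therefore $P(L\ge m)\le\delta^m$.

For $m\le L$, (4.4) gives
$$J_{j_m}\ge c_2J_{k_m-1}\ge c_2\,q^-_{k_m}\,q^-_{k_m+1}\,J_{j_{m+1}} .$$
Moreover, $J_{j_{L+1}}\ge c_2\liminf_kJ_k\ge c$. The indices $k_m,k_m+1$ are all distinct, so
$$1/f\le C(j_1)\,(c_2c_1^2)^{-L}\,\Pi .$$
Given $p$, take $\delta<(c_2c_1^2)^{2p}$. The claim follows from (4.1) and the Cauchy–Schwarz inequality. ∎

## 5. Proof of Theorem 1.4

The main step does not require (IP).

**Proposition 5.1.** *Let $d=2$. Suppose $P$ is not balanced, $Q$ exists, and $E[1/f]<\infty$. Then $\mathbb P^0(|X_N|\le M\sqrt t)\to0$ as $t\to\infty$, for every $M$.*

The idea is as follows. If $Q$ exists, the normalized mass in a box of side $R$ has vanishing fluctuations. A change at one site that affects the large-scale motion changes this mass by order $1/R$. The box has $R^2$ sites, so such changes would add up to fluctuations of order one.

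*Proof.* Let $R=\sqrt t$. Fix $\varphi\in C_c^\infty(\mathbb R^2)$ with $\varphi\ge0$ and $\int\varphi=1$. Put
$$u(x)=E^x_\omega\varphi(X_N/R),\qquad F=\lambda\sum_xu(x)=\lambda\sum_y\pi_t(y)\varphi(y/R),\qquad\hat F=\min(F,2).$$
By (2.2) and the spatial ergodic theorem, $F\to1$ in $L^1(P)$. Hence $\operatorname{Var}\hat F\to0$.

*Step 1: a weak limit.* For $y\in\mathbb R^2$ and $z=\lfloor Ry\rfloor$, let $\Psi_t(y,\omega)$ be the vector $(R\nabla_eu(z))_{e\in\mathcal E_d}$ computed in the environment $\sigma_{-z}\omega$. Multiply Lemma 2.1(3) by $\lambda(1+\pi(x))$, sum over $x$, and use $\lambda\pi G_t=\pi$. This gives
$$\int E\big[(\pi_t(0)+f)|\Psi_t(y)|^2\big]\,dy\le C\lambda\sum_x\varphi(x/R)^2\le C.\tag{5.1}$$
Let $\mu_t$ be the annealed law of $X_N/R$. Every sequence $t\to\infty$ has a subsequence along which $\Psi_t\to\Psi$ weakly in $L^2(dy\otimes Q)$ and $\mu_t\to\mu$ vaguely. It suffices to show that $\mu=0$.

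*Step 2: the effect of one site.* Let $q$ be an independent sample from $\nu$, included in the expectation $E$. Take $\zeta\in C_c(\mathbb R^2)$, and let $\zeta_z$ be its average over $\{y:\lfloor Ry\rfloor=z\}$. Take a bounded measurable $g(\omega,q)$ that depends on finitely many sites. Consider
$$I_t=R^{-1}\sum_z\zeta_z\,E\big[(\hat F(\omega^{z,q})-\hat F(\omega))\,g(\sigma_z\omega,q)\big].$$
Exchanging $q$ and $\omega(z)$ shows that
$$I_t=E\Big[\hat F\cdot R^{-1}\sum_z\zeta_z\,\bar g(\sigma_z\omega)\Big],\qquad\bar g(\omega)=\int\big(g(\omega^{0,q},\omega(0))-g(\omega,q)\big)\,\nu(dq).$$
The function $\bar g$ is bounded, local and centered. Because $d=2$, the variable $R^{-1}\sum_z\zeta_z\bar g(\sigma_z\omega)$ has bounded variance. Hence $|I_t|\le C(\operatorname{Var}\hat F)^{1/2}\to0$.

On the other hand, summing Lemma 2.1(2) over $x$ gives
$$F^z-F=(1-\lambda)\,\pi_t^z(z)\,(q-\omega(z))\cdot\nabla u(z).$$
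Also $\hat F^z-\hat F=\vartheta(F^z-F)$, where $\vartheta\in[0,1]$ and $E[1-\vartheta]\le2P(F>2)\to0$. Therefore
$$I_t=\int\zeta(y)\,E\big[a_t\,g\,(q-\omega(0))\cdot\Psi_t(y)\big]\,dy ,$$
where $a_t=a_t(y,\omega,q)$ is $(1-\lambda)\vartheta\pi^z_t(z)$ computed in $\sigma_{-z}\omega$.

Put $f'=f(\omega^{0,q})$. By (2.2), $E|a_t-f'|\to0$ uniformly in $y$. By Lemma 2.1(1), $0\le a_t\le\pi_t(0)/\kappa$, and so $f'\le f/\kappa$. The Cauchy–Schwarz inequality and (5.1) give
$$\int|\zeta|\,E\big[|a_t-f'|\,|\Psi_t|\big]dy\le C\Big(\sup_yE|a_t-f'|\Big)^{1/2}\Big(\int E\big[(a_t+f')|\Psi_t|^2\big]dy\Big)^{1/2}\to0 .$$
Since $f'/f$ is bounded, we may pass to the weak limit and obtain
$$\int\zeta(y)\,E\big[f'g\,(q-\omega(0))\cdot\Psi(y)\big]\,dy=0 .$$
As $\zeta$ and $g$ are arbitrary and $f'>0$, we conclude that $(q-\omega(0))\cdot\Psi(y,\omega)=0$ for a.e. $(y,\omega,q)$.

*Step 3: conclusion.* The equation for $u$ gives $|Ku-u|\le C\lambda$. Hence $|\omega(0)\cdot\Psi_t|\le C/R$, and so $\omega(0)\cdot\Psi=0$. It follows that $q\cdot\Psi=0$ a.e., for $\nu$-a.e. $q$. Since $P$ is not balanced, we can fix such a $q$ with $b(q)\ne0$.

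The hypothesis $E[1/f]<\infty$ says that $1/f\in L^2(Q)$. Therefore $E\Psi_t=E_Q[\Psi_t/f]$ converges weakly in $L^2(dy)$ to $E\Psi$, and $q\cdot E\Psi=0$.

By translation invariance, $Eu(z)=\int\varphi(z/R+x)\,\mu_t(dx)$. So the $e$-component of $E\Psi_t(y)$ converges boundedly to $e\cdot\nabla\bar u(y)$, where $\bar u(y)=\int\varphi(y+x)\,\mu(dx)$. We obtain $b(q)\cdot\nabla\bar u=0$.

An integrable function that is constant along a direction vanishes. Thus $\mu(\mathbb R^2)=\int\bar u=0$. ∎

*Proof of Theorem 1.4.* If $P$ is balanced, $Q$ exists by [La]. Suppose $P$ is not balanced. If $Q$ existed, Proposition 4.1 would give $E[1/f]<\infty$. Proposition 5.1 would then contradict the tightness of $X_N/\sqrt t$, which follows from (IP). So $Q$ does not exist.

Let $f_k=\sum_xp_k(x,0)$. Then $f_k=\mathcal T^k1$, where $\mathcal Tg(\omega)=\sum_e\omega(-e,e)g(\sigma_{-e}\omega)$ is a positive contraction of $L^1(P)$. By Krengel's stochastic ergodic theorem [Kr, Section 3.4], the Cesàro averages of $f_k$ converge in probability to a nonnegative $\mathcal T$-invariant function in $L^1$. This function is zero, since otherwise it would define $Q$.

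By translation invariance,
$$E\sum_x\min\big(p_k(0,x),\mathbb P^0(X_k=x)\big)=E\sum_x\min\big(p_k(-x,0),\mathbb P^0(X_k=x)\big)\le E\min(f_k,1).$$
By concavity, the Cesàro averages of the right side tend to zero. This is (1.2).

Finally, suppose (1.1) held for some measurable $f\ge0$. Then $f$ would not vanish a.e., and the left side above would have limit inferior at least $E\min(f,1)>0$. This contradicts (1.2). ∎

## 6. From exit distributions to an equivalent measure

Throughout this section $d\ge3$ and (H) holds. We use the norm $|\cdot|_A$ given by the matrix in (H), suitably scaled.

**Proposition 6.1.** *Condition (E) holds, and $\|f-E[f\mid\mathcal F_r]\|_2\le Cr^{-1/5}$.*

We first bound the Green function by comparing the motion between shells with a birth-and-death chain. We then show that $\pi_{2t}/\pi_t$ is almost local and also varies slowly in space. By independence, it must be almost deterministic.

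### 6.1. Green function estimates

**Lemma 6.2.** *Let $U$ be bounded and open, and let $\psi$ be smooth with $\operatorname{tr}(A\nabla^2\psi)=0$ near $\overline U$. Then*
$$\sup_{x,T}\big|E^x_\omega\psi(X_T/r)-\psi(x/r)\big|\to0\quad\text{in probability.}$$
*The supremum is over $x\in rU$ and stopping times $T$ not exceeding the exit time from $rU$.*

*Proof.* Fix a small $s>0$. A *move* from $y$ runs the walk until it leaves $B(y,sr)$. Let $srZ$ be its displacement.

Cover $rU$ by boundedly many balls $B(z,sr)$, and apply (H) in each $B(z,15sr)$. The polynomials in (H) form a finite-dimensional translation-invariant space. By optional stopping, the following holds with probability tending to one. For all $y\in rU$, we have $|E^y_\omega g(Z)|\le s^2$ for every $g$ in a fixed basis of those polynomials that vanish at $0$.

By Taylor's formula, a move changes the mean of $\psi(X/r)$ by $O(s^3)$. It increases the mean of $|X/r|^2$ by at least $s^2/2$. So the expected number of moves begun before $T$ is $O(s^{-2})$. Completing the last move changes $\psi(X/r)$ by $O(s)$. The total error is $O(s)$, and $s$ is arbitrary. ∎

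Apply the lemma to $\psi(x)=|x-z|_A^{2-d}$ in annuli. Taking $z$ to be the center of a neighboring block shows that $\theta(s)\to0$ for suitable $c_0,C_0$. Taking $z=0$ shows that
$$\rho_k^\pm:=\frac{1-q_k^\pm}{q_k^\pm}\to2^{\mp(d-2)}$$
in probability. By Proposition 3.1, the convergence holds in every $L^p$. Separating even and odd indices gives, for every $\varepsilon>0$,
$$\|\rho^\pm_{j+1}\cdots\rho^\pm_k\|_p\le\prod_{i=j+1}^k\|\rho_i^\pm\|_{2p}\le C_{p,\varepsilon}\,2^{(\mp(d-2)+\varepsilon)(k-j)}.\tag{6.1}$$

**Lemma 6.3.** *For every $\varepsilon>0$, the variable $\mathcal X_\varepsilon=\sup_x(1+|x|)^{d-2-\varepsilon}G(x,0)$ has all moments. Moreover,*
$$\Big\|\max_{|x|_A\le2^k}P^x_\omega(T_0<T_{S_{k+1}})^{-1}\Big\|_p\le C_{p,\varepsilon}\,2^{(d-2+\varepsilon)k}.$$

*Proof.* Follow the indices of the successive distinct shells visited by the walk.

Put $\phi_k=\sum_{j\ge k}\rho^+_1\cdots\rho^+_j$. Then $\phi$ evaluated at the current index is a supermartingale, and it drops by one whenever the index leaves $0$. By ellipticity, each stay at index $0$ includes a bounded expected number of visits to the origin. Hence $G(x,0)\le C\phi_0$ for all $x$, and $G(x,0)\le C\phi_k$ when $|x|_A>2^k$. The first claim follows from (6.1).

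For the second claim, put $\phi'_m=\sum_{j=m}^k\rho^-_{j+1}\cdots\rho^-_k$, so that $\phi'_k=1$ and $\phi'_{k+1}=0$. This gives a submartingale until the index reaches $0$ or $k+1$. Thus $P^x_\omega(T_0<T_{S_{k+1}})\ge1/\phi'_0$ on $S_k$, and hence also inside $S_k$. Apply (6.1). ∎

**Lemma 6.4.** *For every $\varepsilon>0$, we have $t^{-\varepsilon}\le\pi_t(0)\le t^\varepsilon$ w.o.p.*

*Proof.* Fix a small $\varepsilon$. By Lemma 6.3 and a union bound, the following hold w.o.p. for all $x,y\in B_{t^2}$ and $1\le r\le t$:
$$G(x,y)\le t^\varepsilon(1+|x-y|)^{2-d},$$
$$P^x_\omega(\text{the walk hits }y\text{ before leaving }B(y,Cr))\ge t^{-\varepsilon}r^{2-d}\quad\text{if }|x-y|\le r .$$
For $x\in B_t$, let $\tau$ be the exit time from $B(x,(C+1)r)$. Its mean is then at least $ct^{-\varepsilon}r^2$ from the center, and at most $Ct^\varepsilon r^2$ from every point.

Take $r=t^{1/2+\varepsilon}$. Since $E^x_\omega\tau\le t+P^x_\omega(\tau>t)\max_yE^y_\omega\tau$, we get $P^x_\omega(\tau>t)\ge ct^{-2\varepsilon}$. To travel distance $t^{1/2+5\varepsilon}$ by time $t$, the walk needs $t^{3\varepsilon}$ consecutive such exits, each taking time at most $t$. This has probability at most $\exp(-ct^\varepsilon)$.

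Since $\varepsilon$ is arbitrary, $\mathbb P^0(|X_N|>t^{1/2+\varepsilon})$ decays faster than every power of $t$. This probability is the mean of $\lambda\sum_{|x|>t^{1/2+\varepsilon}}G_t(x,0)$. The remaining part of $\pi_t(0)$ is at most $Ct^{3\varepsilon}$ w.o.p.

For the lower bound take $r=t^{1/2-\varepsilon}$. The exit time from $B_{Cr}$ has mean at most $Ct^{1-\varepsilon}$ from every point, so it exceeds $t$ with probability at most $\exp(-ct^\varepsilon)$. Hence $G_t(x,0)\ge ct^{-\varepsilon}r^{2-d}$ on $B_r$, and $\pi_t(0)\ge ct^{-3\varepsilon}$. ∎

By (2.1) and this lemma, (2.3) applies to factors $\pi_t$ and $1/\pi_t$.

### 6.2. Existence of an equivalent measure

**Lemma 6.5.** *For $2\le r\le t$, we have $\|\pi_t(0)-E[\pi_t(0)\mid\mathcal F_r]\|_2\lessapprox r^{-1/4}$.*

*Proof.* Let $u=G_t(\cdot,0)$. By Lemma 2.1, $|\pi^z_t(0)-\pi_t(0)|\le C\pi_t(z)|\nabla u|(z)$.

Put $a=\sup_{|x|\ge r-1}u(x)$, so that $a\le C\mathcal X_{1/2}r^{-1/2}$. The function $\Theta(s)=a^2-(a-s)_+^2$ is concave and nondecreasing, with $\Theta(0)=0$ and $\Theta(s)\le2as$. Since $(1-\lambda)(u-Ku)=1_{\{0\}}-\lambda u$,
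$$\Theta(u)-(1-\lambda)K\Theta(u)=\lambda\big(\Theta(u)-u\Theta'(u)\big)+\Theta'(u)1_{\{0\}}+(1-\lambda)\sum_e\omega(\cdot,e)\big(\Theta'(u)\nabla_eu-\nabla_e\Theta(u)\big).$$
All terms on the right are nonnegative. Outside $B_r$, the last bracket equals $(\nabla_eu)^2$. Summing against $\pi_t$ and using (2.1) gives
$$\sum_{|z|>r}\pi_t(z)|\nabla u|^2(z)\le C\lambda\sum_z\Theta(u(z))\le Ca\,\pi_t(0).$$
Now apply (2.4) with $\Lambda=B_r$. For $|z|\le t^2$, the extra factor $\pi_t(z)$ is removed by (2.3). The sites $|z|>t^2$ are negligible, because $u(z)\le t(1-\lambda)^{|z|}$. ∎

*Proof of Proposition 6.1.* Write $\alpha=\pi_t$, $\beta=\pi_{2t}$ and $w=\beta/\alpha$. By (2.1), $\alpha\ge(1-\lambda)\alpha K$ and $\beta\ge(1-\lambda)\beta K$. Translation invariance gives $E[(\sqrt{\alpha\beta}K)(0)]=E\sqrt{\alpha\beta}(0)\le1$. Hence, with all terms evaluated at the origin,
$$E\Big[\sqrt{(\alpha K)(\beta K)}-\sqrt{\alpha\beta}K\Big]\le2\lambda .$$
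Lagrange's identity gives, again at the origin,
$$(\alpha K)(\beta K)-(\sqrt{\alpha\beta}K)^2\ge\kappa^2\alpha(e_1)\alpha(-e_1)\big(\sqrt{w(e_1)}-\sqrt{w(-e_1)}\big)^2 .$$
By (2.3), these two displays imply $\|w(2e_1)-w(0)\|_2\lessapprox t^{-1/2}$. Take $r=\lceil t^{2/5}\rceil$. The triangle inequality gives $\|w(4re_1)-w(0)\|_2\lessapprox t^{-1/10}$.

Put $\tilde w=E[\beta(0)\mid\mathcal F_r]/E[\alpha(0)\mid\mathcal F_r]$. Lemma 6.5, Jensen's inequality and (2.3) give $\|w(0)-\tilde w\|_2\lessapprox t^{-1/10}$. The variable $\tilde w$ is independent of its shift by $4re_1$. Therefore $\operatorname{Var}\tilde w\lessapprox t^{-1/5}$, and so
$$\|\beta(0)-(E\tilde w)\alpha(0)\|_2\lessapprox t^{-1/10}.$$
Both $\alpha(0)$ and $\beta(0)$ have mean one, so $|E\tilde w-1|\lessapprox t^{-1/10}$. We conclude that
$$\|\pi_{2t}(0)-\pi_t(0)\|_2\lessapprox t^{-1/10}.$$

Every $L^p$ norm of $\pi_t(0)$ is $\lessapprox1$. By interpolation, $\pi_{2^j}(0)$ is Cauchy in every $L^p$. Its limit $f$ has mean one and all positive moments. By (2.1), $f\,dP$ is invariant.

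For dyadic $t$ we have $\|f-\pi_t(0)\|_2\lessapprox t^{-1/10}$. With Lemma 6.4, this gives $P(f<t^{-2\varepsilon})\le C_\varepsilon t^{-1/5+3\varepsilon}$. Since $\varepsilon$ can be arbitrarily small, $f$ has all negative moments. The bound on $f-E[f\mid\mathcal F_r]$ follows from Lemma 6.5 with a dyadic $t\asymp r^{5/2}$.

Finally, if $v\ne0$, the exit position from $B_r$ divided by $r$ would converge to $v/|v|$. This contradicts (H) for linear $g$. ∎

## 7. Proof of Theorem 1.5

It remains mainly to show that (E) implies (UIP). Assume $d\ge3$ and (E).

In this section and the next, norms are taken under $Q$, jointly with the walk from the origin and with independent geometric variables. By (2.3), changing between $P$ and $Q$ does not affect estimates written with $\lessapprox$.

The plan is to show that the quenched mean and covariance of $X_N$ are concentrated at typical points. A heat kernel bound then shows that the walk from any point spends most of its time at typical points.

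### 7.1. A heat kernel bound

**Lemma 7.1.** *For every $p$, we have $\|\sup_yp_n(0,y)\|_p\lessapprox n^{-d/2}$. The variable $\mathcal X=\sup_z(1+|z|)^{1/3}G(0,z)$ has all moments.*

*Proof.* Let $M=\max_{B_{n+1}}(\pi+1/\pi)$. For $u$ supported in $B_n$, invariance of $\pi$ gives
$$\|u\|^2_{\ell^2(\pi)}-\|Ku\|^2_{\ell^2(\pi)}\ge\kappa^2\sum_y\pi(y)\sum_i\big(u(y+e_i)-u(y-e_i)\big)^2 .$$
Apply Nash's inequality on each coset of $2\mathbb Z^d$. The right side is then at least
$$cM^{-C}\|u\|_{\ell^2(\pi)}^{2+4/d}\,\|u\|_{\ell^1(\pi)}^{-4/d}.$$
The operator $K$ killed outside $B_n$ contracts $\ell^1(\pi)$. By iteration, its $m$th power has norm at most $CM^Cm^{-d/4}$ from $\ell^1(\pi)$ to $\ell^2(\pi)$. The same holds for its adjoint, the killed $\check K$. Composing the two bounds gives $p_n(0,y)\le CM^Cn^{-d/2}$, and $\|M\|_p\lessapprox1$ for all $p$.

For the second claim, $p_n(0,z)=0$ when $n<|z|$. Hence $\mathcal X\le\sum_n(1+n)^{1/3}\sup_yp_n(0,y)$. ∎

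### 7.2. The quenched mean and covariance

Put
$$\chi(x)=E^x_\omega[X_N-x],\qquad V(x)=E^x_\omega[(X_N-x)(X_N-x)^T].$$
Let $N_j$ be the partial sums of independent copies of $N$.

**Lemma 7.2.** *For every $p$, we have $\|\max_{k\le n}|X_k|\|_p\lessapprox n^{1/2}$. There are $c_3\in(0,1)$ and a positive definite $\Sigma$ such that*
$$\|\chi(0)\|_2\le Ct^{1/2-c_3},\qquad\|V(0)-t\Sigma\|_2\le Ct^{1-c_3}.$$

*Proof.* Let $g$ be a polynomial, $u=\lambda G_tg$, $p\ge2$ and $1\le r\le t$. By Lemma 2.1, the sum in (2.4) for $F=u(0)$ and $\Lambda=\emptyset$ is at most
$$C\sum_zG_t(0,z)^2|\nabla u|^2(z)\le C\mathcal X^2\sum_{|z|\le r}|\nabla u|^2(z)+C\mathcal Xr^{-1/3}E^0_\omega[g(X_N)^2].$$
Therefore
$$\|u(0)-E_Qu(0)\|_p\lessapprox r^{d/2}\max_{|z|\le r}\|\nabla u(z)\|_p+r^{-1/6}\|g(X_N)\|_p.\tag{7.1}$$

*Step 1: the mean.* We have $\chi=(1-\lambda)(b(\omega(\cdot))+K\chi)$ and $|\chi|\le t-1$. Hence $|\chi-K\chi|\le2$. Apply the inequality
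$$|y|^p\ge|x|^p+p|x|^{p-2}x(y-x)+c_p|y-x|^p$$
with $x=\chi_i(0)$ and $y=\chi_i(X_1)$. Stationarity gives $\|\nabla\chi(0)\|_p\le C\|\chi(0)\|_p^{1-1/p}$.

Use (7.1) with $g(x)=x_i$ and $r=t^{1/(2dp)}$, and put $\gamma=1/(12dp)$. Since $v=0$, we have $E_Q\chi(0)=0$. Thus
$$\|\chi(0)\|_p\lessapprox t^{1/(4p)}\big(1+\|\chi(0)\|_p^{1-1/p}\big)+t^{-\gamma}\|X_N\|_p .$$
By Young's inequality,
$$\|\chi(0)\|_p\lessapprox t^{1/4}+t^{-\gamma}\|X_N\|_p.\tag{7.2}$$

*Step 2: the displacement.* Let $D(n)=\|\max_{k\le n}|X_k|\|_p$ and $\beta=\limsup_n\log D(n)/\log n\le1$. The sequence
$$M_j=X_{N_j}-\sum_{i<j}\chi(X_{N_i})$$
is a martingale with stationary increments. Take $k=\lceil t^\gamma\rceil$. Then $N_k\ge t^{1+\gamma}/4$ w.o.p.

The largest displacement within one of the first $k$ intervals has $L^p$ norm $\lessapprox k^{1/p}t^\beta$. Together with Burkholder's inequality and (7.2), this gives
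$$D(t^{1+\gamma}/4)\lessapprox t^{\gamma/2+\beta}+t^{\gamma+1/4}.$$
Hence $(1+\gamma)\beta\le\max(\beta+\gamma/2,\ \gamma+1/4)$, which forces $\beta\le1/2$. The bound on $\chi$ now follows from (7.2).

*Step 3: concentration of $V$.* Conditioning on the first step gives
$$|V-KV|(0)\le C\big(1+\max_e|\chi(e)|+\lambda|V(0)|\big).$$
By stationarity,
$$\|\nabla V(0)\|_2^2\le C\|V(0)\|_2\,\|(V-KV)(0)\|_2\lessapprox t^{3/2}.$$
For $g(x)=x_ix_j$ we have $u(z)=z_iz_j+z_i\chi_j(z)+z_j\chi_i(z)+V_{ij}(z)$. Apply (7.1) with $r=t^{1/(4d)}$. This gives $\|V(0)-E_QV(0)\|_2\le Ct^{1-c}$.

*Step 4: the limiting covariance.* Fix $c\in(0,1)$ with $\|\chi(0)\|_2\le Ct^{1/2-c}$. For $t\le n\le t^2$ and $k=\lfloor n/(t-1)\rfloor$, we have $\|N_k-n\|_2\le Ct\sqrt k$. Step 2 therefore gives
$$\|X_n-X_{N_k}\|_2\lessapprox(t\sqrt k)^{1/2}.\tag{7.3}$$
If $t^{1+c/2}\le n\le t^{1+c}$, it follows that $\|X_n-M_k\|_2\lessapprox\sqrt n\,t^{-c/8}$. The covariance of $M_k$ is $kE_Q[V(0)-\chi(0)\chi(0)^T]$. Hence
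$$\big|n^{-1}E_QE^0_\omega[X_nX_n^T]-t^{-1}E_QV(0)\big|\lessapprox t^{-c/8}.$$
Use the same $n$ for $t$ and for $t'\in[t,2t]$. This shows that both normalized matrices converge at a polynomial rate to one limit $\Sigma$.

If $\Sigma$ were degenerate, then with probability tending to one $X_n$ would lie in the intersection of a slab and a ball containing at most $n^{d/2-c'}$ sites, for some $c'>0$. This contradicts Lemma 7.1. ∎

### 7.3. The invariance principle

*Proof of Theorem 1.5.* Proposition 6.1 shows that (H) implies (E). Lemma 7.1 shows that (E) implies transience.

Suppose (UIP) holds. The exit position from a ball is a.s. a continuous functional of a nondegenerate Brownian path. By compactness of the set of rescaled starting points and optional stopping, (H) holds with $A=\Sigma$.

Finally, assume (E). Fix a small $\eta>0$. For dyadic $m$, put $t=m^{1-\eta}$ and
$$\mathfrak e(y)=m^{-1/2}|\chi(y)|+m^{-1}|V(y)-t\Sigma|.$$
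Then $E\mathfrak e(y)\lessapprox m^{-c_3/2}$. By Lemmas 7.1 and 7.2, Markov's inequality and the Borel–Cantelli lemma, the following hold a.s. for all large dyadic $m$.

1. From every $x\in B_m$, with quenched probability at least $1-m^{-10}$, the walk moves by at most $m^{1/2+\eta}$ up to time $m^{1+\eta}$, and by at most $m^{1/2-\eta/4}$ up to time $N$.
2. $p_l(x,y)\le m^\eta l^{-d/2}$ for all $x\in B_m$, all $y$, and $1\le l\le m^2$.
3. $\sum_{|y|\le2m^{1/2+\eta}}\mathfrak e(y)\le m^{d/2+d\eta-c_3/4}$.

Let $n\in[m,2m]$ and $|x|\le m^{1/2+\eta}$. Fix $T$ and put $k=\lceil Tm^\eta\rceil$. With $P^x_\omega$-probability tending to one, we have $m^{1-2\eta}\le N_1\le N_k\le m^{1+\eta}$, and the walk stays in the ball of (3) until time $N_k$. By (2) and (3), the expectation of $\sum_{j=1}^k\mathfrak e(X_{N_j})$ on this event is at most
$$C_T\,m^{(2d+2)\eta-c_3/4}.$$
This tends to zero if $\eta$ is small.

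Consider the increments $(X_{N_{j+1}}-X_{N_j})/\sqrt n$ for $1\le j\le k$. In probability, the absolute values of their conditional means sum to $o(1)$. Their first $j$ conditional covariances sum to $jt\Sigma/n+o(1)$. The conditional Lindeberg condition follows from (1) and $|X_N-X_0|\le N$.

By the martingale functional central limit theorem [JS, Theorem VIII.3.33], the process $(X_{N_{1+\lfloor sn/t\rfloor}}-X_{N_1})/\sqrt n$ converges to Brownian motion with covariance $\Sigma$. Moreover, $N_{\lfloor sn/t\rfloor}/n\to s$ locally uniformly in probability. By (1), the displacements within all the intervals $[N_j,N_{j+1}]$, $0\le j\le k$, are $o(\sqrt n)$ with probability tending to one. All these estimates are uniform in $x$, so (UIP) holds. ∎

## 8. Proof of Theorem 1.6

By Theorem 1.5, the results of Sections 6 and 7 are all available. We first show that the quenched law is close to Gaussian after smoothing slightly below the diffusive scale. We then remove the smoothing by showing that
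$$u_n=p_n(0,\cdot)/\pi$$
varies slowly.

### 8.1. The smoothed law

Fix a Schwartz function $\varrho\ge0$ with integral one whose Fourier transform is supported in the unit ball. Put $\varrho_\ell(x)=\ell^{-d}\varrho(x/\ell)$.

**Lemma 8.1.** *There is $\eta\in(0,1/4)$ such that, for $\ell=n^{1/2-\eta}$,*
$$E_Q\sum_y\Big|\sum_x\varrho_\ell(x)p_n(0,y-x)-\mathfrak g_n(y)\Big|\lessapprox n^{-\eta}.$$

*Proof.* Let $t=n^{1/(1+c_3)}$ and $k=\lfloor n/(t-1)\rfloor\asymp t^{c_3}$. For $|\zeta|\le t^{-1/2}$, Taylor's formula and Lemma 7.2 give
$$E_Q\big|E^0_\omega e^{i\zeta\cdot X_N}-e^{-t\zeta\cdot\Sigma\zeta/2}\big|\lessapprox|\zeta|t^{1/2-c_3}+|\zeta|^3t^{3/2}.$$
By the Markov property and stationarity, the corresponding error for $X_{N_k}$ is at most $k$ times as large.

Now use (7.3) and $|kt-n|\le Ct$. For a small $\eta_0>0$ and $|\zeta|\le n^{-1/2+\eta_0}$, we obtain
$$E_Q\big|E^0_\omega e^{i\zeta\cdot X_n}-e^{-n\zeta\cdot\Sigma\zeta/2}\big|\lessapprox n^{3\eta_0}k^{-1/4}\le Cn^{-\eta_0}.$$
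Take $\eta=\eta_0/(d+1)$. By Fourier inversion, each summand in the lemma has mean $\lessapprox\ell^{-d}n^{-\eta_0}+\ell n^{-(d+1)/2}=2n^{-d/2-\eta}$. By Lemma 7.2, the sites $|y|>n^{1/2+\varepsilon}$ are negligible. ∎

### 8.2. Regularity of the density

Call $x$ *even* if $x\leftrightarrow0$.

**Lemma 8.2.** *Uniformly over even $x$, we have $E_Q\sum_y|u_n(y+x)-u_n(y)|\lessapprox|x|n^{-1/2}$.*

*Proof.* Let $H_n$ be the $Q$-mean of the Shannon entropy of $p_n(0,\cdot)$. Then $H_n\le d\log(2n+1)$. By stationarity, $H_{n+1}-H_n$ is the mutual information of $X_1$ and $X_{n+1}$ given $\omega$. By the data processing inequality it is nonincreasing in $n$, and hence at most $C\log n/n$.

Stationarity also gives $E_Q\sum_y\pi u_n\log u_n=-H_n-E_Q\log f$. Since $u_{n+1}=\check Ku_n$ and $\pi\check K=\pi$,
$$H_{n+1}-H_n=E_Q\sum_y\pi(y)\big[\check K(u_n\log u_n)-\check Ku_n\log\check Ku_n\big](y).$$
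The bracket is the entropy of $u_n$ under one reversed step from $y$. It is at least the variance of $\sqrt{u_n}$ under that step. So, for all $e,e'\in\mathcal E_d$,
$$E_Q\sum_y\pi(y)\big(\sqrt{u_n(y+e)}-\sqrt{u_n(y+e')}\big)^2\le C\frac{\log n}n .$$
Apply the Cauchy–Schwarz inequality, using $\sum_y\pi(y)u_n(y+e)\le1/\kappa$. Then remove the weight $\pi$ by (2.3). This proves the lemma for $x=e-e'$. Every even $x$ is a sum of at most $C|x|$ such vectors. ∎

### 8.3. The local limit theorem

*Proof of Theorem 1.6.* Let $\ell$ be as in Lemma 8.1, and put
$$s(y)=\sum_{x\text{ even}}\varrho_\ell(x)\pi(y-x).$$
Approximate $f$ by $E[f\mid\mathcal F_{\sqrt\ell}]$. Proposition 6.1 and independence give $\|s(y)-1/2\|_{L^2(P)}\le C\ell^{-1/10}$.

For $y\leftrightarrow n$, only even $x$ contribute to the smoothed law. Therefore
$$\sum_x\varrho_\ell(x)p_n(0,y-x)-\tfrac12u_n(y)=u_n(y)\big(s(y)-\tfrac12\big)+\sum_{x\text{ even}}\varrho_\ell(x)\pi(y-x)\big(u_n(y-x)-u_n(y)\big).$$
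Sum the absolute values over $y\in B_n$ with $y\leftrightarrow n$, and take expectations. By Lemmas 7.1 and 7.2, the first term contributes $\lessapprox\ell^{-1/10}$. By Lemma 8.2 and (2.3), the second contributes $\lessapprox\ell n^{-1/2}$.

Combine this with Lemma 8.1, and multiply by $\pi(y)$ using (2.3). The Gaussian mass outside $B_n$ is negligible. We obtain $E\delta_n\le Cn^{-c}$.

For almost sure convergence, take $n_j=j^M$ with an integer $M>1/c$. Then $\delta_{n_j}\to0$ a.s. Let $n_j\le n\le n_{j+1}$ and $m=n-n_j$. Since $K^m$ contracts total variation and preserves $\pi$,
$$\delta_n\le\delta_{n_j}+2\sum_x\pi(x)E^x_\omega\big|\mathfrak g_{n_j}(x)-\mathfrak g_n(X_m)\big|.\tag{8.1}$$

Note that $m\le Cn_j^{1-1/M}$. By Lemma 7.2 and the Borel–Cantelli lemma, the following holds a.s. for large $j$. From every $x\in B_{n_j}$, with quenched probability at least $1-n_j^{-10d}$, the walk moves by at most $n_j^{1/2-1/(4M)}$ during its first $n_{j+1}-n_j$ steps. Since $f$ has all moments, we also have $\sup_x\pi(x)(1+|x|)^{-\varepsilon}<\infty$ a.s. for every $\varepsilon>0$.

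The sites $x\in B_{n_j}$ therefore contribute $O(n_j^{\varepsilon-1/(4M)})$ to the sum in (8.1). The other sites contribute an exponentially small amount, because $m\le n_j/2$. Hence $\delta_n\to0$ a.s.

Finally, Jensen's inequality gives
$$\sum_{x\leftrightarrow n}|\mathbb P^0(X_n=x)-2\mathfrak g_n(x)|\le E\delta_n\le Cn^{-c}.$$
By the growth bound on $\pi$, this sum still tends to zero a.s. when it is weighted by $\pi(x)$. Together with $\delta_n\to0$, this proves (1.1). ∎
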